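\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\FA}{FA}
\DeclareMathOperator{\FL}{FL}

\begin{document}

\title{Filling loops in manifolds with a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C23 (53C22, 53A10, 49Q05)}

\begin{abstract}
We prove uniform filling inequalities for loops in non-collapsed Riemannian manifolds with Ricci curvature bounded below. A loop of length at most $r$ which is contractible in the $r$--ball about its base point bounds a disc of area at most $Cr^2$ and can be contracted through loops of length at most $Cr$. As a consequence, the length of the shortest closed geodesic in a closed manifold is bounded in terms of the dimension, lower bounds on Ricci curvature and volume, and an upper bound on the diameter. The same holds for the area of the smallest minimal two-sphere if the fundamental group is finite. This extends work of Nabutovsky--Rotman and Wu--Zhu.
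\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Every closed Riemannian manifold carries a closed geodesic, by the theorem of Lyusternik and Fet. By Sacks--Uhlenbeck \cite{SU81} it also contains a branched minimal two-sphere, unless its universal cover is contractible. The problem of bounding the size of these objects goes back to Gromov \cite{Gro83} for geodesics and to Nabutovsky--Rotman \cite{NR06} for surfaces. We consider it in the class $\cM(n,v,D)$ of closed connected Riemannian manifolds of dimension $n\ge2$ with
$$\Ric\ge-(n-1),\qquad \vol(M)\ge v,\qquad \diam(M)\le D.$$

Nabutovsky--Rotman \cite{NR03} bounded the length of the shortest closed geodesic in terms of $n,v,D$ when the \emph{sectional} curvature is bounded below. Wu--Zhu \cite{WZ22} obtained such a bound when $n=4$ and $|\Ric|\le3$, and Rotman \cite{Rot24} treated the case $\Ric\ge n-1$. For $n=4$, $|\Ric|\le 3$ and $H_1(M)=0$, Wu--Zhu \cite{WZ20} also found a stationary integral $2$--varifold of controlled area. Minimal hypersurfaces of controlled volume exist under a lower Ricci bound by Glynn-Adey and Liokumovich \cite{GL17}. To our knowledge it has remained open whether the shortest closed geodesic and, for $n\ge4$, the smallest minimal surface can be bounded on $\cM(n,v,D)$. For $n\ge5$ this seems to have been open even under a two-sided Ricci bound.

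The difficulty is to contract loops in a controlled way. The arguments in \cite{NR03,WZ20,WZ22} rely on control of the local topology, which comes from \cite{GP88} or \cite{CN15}. No such control is available in $\cM(n,v,D)$. The second Betti number can be unbounded \cite{Per97}, and arbitrarily short loops can fail to be contractible \cite{And90}. Pan--Wei \cite{PW22} proved that limits of such manifolds are semi-locally simply connected, but did not estimate areas or lengths. In this article we prove these estimates and solve the problem above.

\begin{defn}
An $r$--loop in a Riemannian manifold $M$ is a Lipschitz loop of length at most $r$ which is contractible in the open ball $B(x,r)$ about its base point $x$.
\end{defn}

\subsection{Filling inequalities}
The \emph{filling area} $\FA(\gamma)$ of a Lipschitz loop $\gamma$ is the infimum of the areas of Lipschitz discs with boundary $\gamma$. The \emph{filling length} $\FL(\gamma)$ is the infimum of all $L$ such that $\gamma$ can be contracted, with fixed base point, through loops of length at most $L$.

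\begin{thm}\label{thm:main}
For all $n\ge2$ and $v,R>0$ there is $C>0$ with the following property. Let $M$ be a complete Riemannian $n$--manifold with
\begin{equation}\label{eq:hyp}
\Ric\ge-(n-1)\qquad\text{and}\qquad \vol B(x,1)\ge v\quad\text{for all }x\in M.
\end{equation}
Then every $r$--loop $\gamma$ in $M$ with $r\le R$ satisfies
$$\FA(\gamma)\le Cr^2\qquad\text{and}\qquad \FL(\gamma)\le Cr.$$
\end{thm}

The area estimate fails without the contractibility assumption, and also without the volume bound; see Examples~\ref{ex:EH} and~\ref{ex:collapse}. We write $\ell(\gamma)$ for the length of $\gamma$.

\begin{cor}\label{cor:main}
Let $M\in\cM(n,v,D)$. There are $C,l_0>0$, depending only on $n,v,D$, such that:
\begin{enumerate}
\item[(i)] If $M$ is simply connected then $\FA(\gamma)\le C(\ell(\gamma)+1)$ for every Lipschitz loop $\gamma$.
\item[(ii)] If $n=3$ then $\FA(\gamma)\le C\ell(\gamma)^2$ whenever $\ell(\gamma)\le l_0$. Gromov--Hausdorff limits of manifolds in $\cM(3,v,D)$ satisfy the same inequality with Sobolev discs in place of Lipschitz discs.
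\end{enumerate}
\end{cor}

The limit spaces in (ii) thus admit a local quadratic isoperimetric inequality. The existence and regularity theorems for area minimizers in \cite{LW17,SW22} therefore apply to them.

\subsection{Closed geodesics and minimal spheres}
By a \emph{minimal two-sphere} we mean a non-constant harmonic map $S^2\to M$. Such a map is a conformal branched minimal immersion.

\begin{thm}\label{thm:appl}
For all $n\ge2$ and $v,D>0$ there is $C>0$ such that every $M\in\cM(n,v,D)$ has the following properties.
\begin{enumerate}
\item[(i)] There is a non-constant closed geodesic in $M$ of length at most $C$.
\item[(ii)] If $\pi_1(M)$ is finite then $M$ contains a minimal two-sphere of area at most $C$.
\end{enumerate}
\end{thm}

Some topological assumption is needed in (ii), since flat tori contain no minimal two-spheres. Our constants are not explicit. We do not know whether the volume bound can be removed from Theorem~\ref{thm:appl}.

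\subsection{Outline}
Our starting point is the method by which Soultanis--Wenger \cite{SW22}, building on White \cite{Whi88}, attach homotopy classes to Sobolev maps. They move a $1$--skeleton into generic position, use an averaging inequality to see that the map behaves well there, and fill the $2$--cells by a local quadratic isoperimetric inequality. In our setting it is the geometry of the target that degenerates, and the isoperimetric inequality holds only in its almost Euclidean part. In Section~\ref{sec:generic} we prove the inequality there. We also show that a generic perturbation moves a loop into this part without changing its local homotopy class.

Theorem~\ref{thm:main} then follows by subdividing loops repeatedly. In Section~\ref{sec:subdiv} we show that an $r$--loop splits into a bounded number of $(r/10)$--loops. This bounds the filling length, as in the work of Papasoglu \cite{Pap96} and Riley \cite{Ril03} on groups, but it may increase the sum of the squared scales. In Section~\ref{sec:area} we show that this sum decreases at scales where $M$ is almost a cone and the local fundamental group is stable. As in the quantitative stratification of Cheeger--Naber \cite{CN13}, all but boundedly many scales are of this kind. Section~\ref{sec:appl} contains the proof of Theorem~\ref{thm:appl} and the examples.

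\section{Preliminaries}

\subsection{Terminology}
Until the end of the proof of Theorem~\ref{thm:main}, $M$ is a complete $n$--manifold satisfying \eqref{eq:hyp}, and $R\ge1$. Unless stated otherwise, constants depend only on $n,v,R$. Balls are open, and $V(t)$ is the volume of a $t$--ball in hyperbolic $n$--space. The Bishop--Gromov inequality gives
$$C^{-1}t^n\le\vol B(x,t)\le V(t)\le Ct^n\qquad\text{for }0<t\le10R.$$
Paths are Lipschitz and are concatenated from left to right.

\subsection{Decompositions of loops}
We say that a loop $\gamma$ \emph{decomposes} into loops $\gamma_1,\dots,\gamma_N$ if there are a finite graph, a Lipschitz map from it to $M$, and two homotopic based edge loops in the graph whose images are $\gamma$ and a product $\prod_i\eta_i\gamma_i\eta_i^{-1}$. The length $L$ of this product is the \emph{length of the decomposition}. Homotopic edge loops are related by first deleting and then inserting backtracks, and this sweeps out no area. Contracting the $\gamma_i$ one at a time we obtain
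\begin{equation}\label{eq:dec}
\FA(\gamma)\le\sum_i\FA(\gamma_i),\qquad \FL(\gamma)\le\max\{\ell(\gamma),L\}+\max_i\FL(\gamma_i).
\end{equation}
Since $M$ is smooth, for every compact set $K\subset M$ there is $l_K>0$ such that loops based in $K$ with $\ell(\gamma)\le l_K$ satisfy
\begin{equation}\label{eq:tiny}
\FA(\gamma)\le\ell(\gamma)^2,\qquad\FL(\gamma)\le2\ell(\gamma).
\end{equation}
No estimate for $l_K$ will be needed.

\subsection{Local covers}
Let $M_{x,t}$ be the Riemannian universal cover of $B(x,t)$, with a base point $\tilde x$ over $x$. For $s\le t$, the ball $B(\tilde x,s)\subset M_{x,t}$ consists of the homotopy classes of paths from $x$ of length less than $s$. It has compact closure if $s<t$. In particular, the Bishop--Gromov inequality holds for balls about $\tilde x$ of radius at most $t$. The following count is due to Anderson \cite{And90}.

\begin{lem}\label{lem:count}
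There is $N_0$ such that, for $t\le R$, every point of $M$ has at most $N_0$ preimages in $B(\tilde x,5t)\subset M_{x,10t}$.
\end{lem}

\begin{proof}
Consider the minimal geodesics from a point $q$ to the points of $B(q,t)$ off its cut locus. Lift them, starting at each such preimage of $q$. The endpoints form disjoint subsets of $B(\tilde x,6t)$, one for each preimage, and each has volume $\vol B(q,t)$. So there are at most $V(6t)/\vol B(q,t)$ preimages.
\end{proof}

For $y\in M$ and $0<t\le1$ set
$$\theta_y(t):=\frac{\vol B(y,t)}{V(t)},\qquad \Theta_y(t):=\frac{\vol B(\tilde y,t)}{V(t)},$$
where the second ball is taken in $M_{y,t}$. Then $\theta_y$ is non-increasing and
\begin{equation}\label{eq:ratio}
v/V(1)\le\theta_y\le\Theta_y\le1.
\end{equation}
The ratio $\Theta_y$ is a version of the local rewinding volume of \cite{HKRX20}. Volume comparison in local covers is also central to \cite{PW22}.

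\begin{lem}\label{lem:stable}
The function $\Theta_y$ is non-increasing. If $t\le t'\le1$ and $\Theta_y(t)<(1+3^{-n})\Theta_y(t')$, then every loop at $y$ of length at most $t/2$ which is contractible in $B(y,t')$ is a $t$--loop.
\end{lem}

\begin{proof}
Let $W(s)$ be the volume of $B(\tilde y,s)\subset M_{y,t'}$. The natural local isometry $M_{y,t}\to M_{y,t'}$ maps the $t$--ball about $\tilde y$ onto the $t$--ball about $\tilde y$. Hence $\Theta_y(t)\ge W(t)/V(t)\ge\Theta_y(t')$.

Suppose a loop $\alpha$ at $y$ of length at most $t/2$ is contractible in $B(y,t')$ but not in $B(y,t)$. If $\beta$ is a path from $y$ of length less than $t/2$, then $\beta$ and $\alpha\beta$ define distinct points of the $t$--ball in $M_{y,t}$ with the same image in $M_{y,t'}$. So the $(t/2)$--ball in $M_{y,t'}$ is covered at least twice. Since $V(t/2)\ge3^{-n}V(t)$, we get
$$\Theta_y(t)\ge\frac{W(t)+W(t/2)}{V(t)}\ge(1+3^{-n})\frac{W(t)}{V(t)}\ge(1+3^{-n})\Theta_y(t').\qedhere$$
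\end{proof}

\subsection{Structure theory}
A ball $B(x,s)$ is called \emph{$\eps$--Euclidean} if its Gromov--Hausdorff distance to the $s$--ball in $\R^n$ is at most $\eps s$. Let $\Sigma(\eps,s)$ be the union of all $s$--balls in $M$ which are not $\eps$--Euclidean. We use the following known results.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item[(a)] There is $\eps_0=\eps_0(n)\in(0,1)$ with the following property. Suppose that $s\le\eps_0$ and $B(z,s)$ is $\eps_0$--Euclidean, and rescale the metric so that $s=4$. Then there is a diffeomorphism $u$ from $B(z,1)$ onto an open subset of $\R^n$ with $u(z)=0$ and
$$\tfrac12\,d(p,q)^{1+\frac1{2n}}\le|u(p)-u(q)|\le2\,d(p,q).$$
\item[(b)] For every $\eps>0$ there is $C=C(n,v,\eps)$ such that
$$\vol\big(\Sigma(\eps,s)\cap B(x,t)\big)\le C(s/t)^{3/2}\,t^n\qquad\text{for }0<s\le t\le1.$$
\item[(c)] For every $\tau>0$ there is $\delta=\delta(n,v,\tau)>0$ with the following property. If $t\le\delta$ and $\theta_y(\delta t)\le(1+\delta)\theta_y(2t)$, then $B(y,t)$ has pointed Gromov--Hausdorff distance less than $\tau t$ to the $t$--ball about the vertex of a geodesic metric cone.
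\end{enumerate}
\end{thm}

Part (a) is the canonical Reifenberg theorem of Cheeger--Jiang--Naber \cite[Theorem 7.10]{CJN21}. Part (c) is the theorem of Cheeger--Colding that almost volume cones are almost metric cones \cite{CC96,CC97}.

Part (b) is the volume estimate of \cite{CN13} for the quantitative stratum of dimension $n-2$. That estimate says that, outside a subset of $B(x,t)$ of volume at most $C(n,v,\eta)(s/t)^{2-\eta}t^n$, every point is the center of a ball of radius at least $s/\eta$ which is $\eta$--close, after rescaling, to a ball in a cone splitting off $\R^{n-1}$. Non-collapsed limit spaces have no singularities of codimension one \cite{CC97}, so this ball is almost Euclidean. If $\eta\le\frac12$ is small in terms of $n,v,\eps$, then volume convergence and the almost maximal volume theorem \cite{Col97,CC97} show that its center lies outside $\Sigma(\eps,s)$.

Finally, we need the segment inequality \cite[Theorem 2.11]{CC96}. Let $\rho\le1$, let $A,A'\subset B(\tilde x,2\rho)\subset M_{x,10\rho}$ be measurable, and let $f\ge0$ be a Borel function. Then
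\begin{equation}\label{eq:segment}
\int_{A\times A'}\int_{[a,a']}f\;da\,da'\le C(n)\,\rho\,(\vol A+\vol A')\int_{B(\tilde x,4\rho)}f,
\end{equation}
where $[a,a']$ is the minimal geodesic, which is unique for almost all pairs. All these geodesics lie in the relatively compact ball $B(\tilde x,4\rho)$, and the proof uses only volume comparison along them. So the incompleteness of the cover plays no role.

\section{Subdividing loops}\label{sec:subdiv}

The point of the next proposition is that the small loops are again contractible at their own scale.

\begin{prop}\label{prop:subdiv}
There is $N$ such that every $r$--loop $\gamma$ based at $x$, with $r\le R$, decomposes into at most $N$ $(r/10)$--loops based in $B(x,r)$. The length of the decomposition is at most $Nr$.
\end{prop}

\begin{proof}
Put $\rho:=r/1000$. Let $Z\ni x$ be a maximal $\rho$--separated subset of $B(x,r)$. Its cardinality is bounded by a constant. For every $q\in B(x,r)$ fix a point $z(q)\in Z$ and a geodesic $\beta_q$ from $q$ to $z(q)$ of length less than $\rho$, with $\beta_x$ constant.

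We build a $2$--complex $K$ with vertex set $Z$. For every ordered pair $(z,z')$ of vertices, consider the paths from $z$ to $z'$ of length at most $3\rho$, up to homotopy in $B(z,10\rho)$ with fixed endpoints. By Lemma~\ref{lem:count} there are at most $N_0$ classes. For each class attach an oriented edge from $z$ to $z'$, and map it to $M$ by a representative of length at most $3\rho$. Then attach one $2$--cell along every closed path of three edges, each traversed in either direction, whose image in $M$ is an $(r/10)$--loop. The number of cells of $K$ is bounded by a constant.

Let $a$ be a path in $B(x,r)$ from $q$ to $q'$ of length at most $\rho$. Denote by $e(a)$ the edge given by the class of $\beta_q^{-1}a\beta_{q'}$, and also its image in $M$. The loop
$$Q(a):=a\,\beta_{q'}\,e(a)^{-1}\beta_q^{-1}$$
has length at most $6\rho$ and is contractible in $B(q,11\rho)$. So it is an $(r/10)$--loop. We also have the following property.

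\smallskip
$(*)$ \emph{Suppose that three such paths form a loop $a_1^{\pm1}a_2^{\pm1}a_3^{\pm1}$ based at $q$ which is contractible in $B(q,3\rho)$. Then $e(a_1)^{\pm1}e(a_2)^{\pm1}e(a_3)^{\pm1}$ bounds a $2$--cell of $K$.}
\smallskip

Indeed, the image of this edge loop has length at most $9\rho$, and the contractions of the $Q(a_i)$ show that it is contractible in $B(z(q),20\rho)$.

Now write $\gamma=a_1\cdots a_{1000}$ with $\ell(a_i)\le\rho$, and set $w:=e(a_1)\cdots e(a_{1000})$. We claim that $w$ is contractible in $K$. Take a Lipschitz disc in $B(x,r)$ with boundary $\gamma$. Triangulate it so finely that the images of all triangles have diameter at most $\rho$ and the images of all edges have length at most $\rho$. We may assume that the boundary edges subdivide the arcs $a_i$. Orient the edges, the boundary edges along $\gamma$. By $(*)$, the assignment $a\mapsto e(a)$ extends to a map from the disc to $K$. Applying $(*)$ to loops of the form $ab(ab)^{-1}$, where $a,b$ are consecutive subarcs of some $a_i$, we see that the boundary of this disc is homotopic to $w$ in $K$. This proves the claim.

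Up to isomorphism there are only boundedly many pairs $(K,w)$, and they can be listed in terms of $n,v,R$ alone. Hence $w$ is homotopic in the $1$--skeleton of $K$ to a product of conjugates of boundaries of $2$--cells, or their inverses, whose total number of edges is bounded by a constant. Finally, $\gamma$ decomposes into $w$ and the loops $Q(a_i)$, with length at most $Cr$. Combining the two decompositions proves the proposition.
\end{proof}

\begin{proof}[Proof of the estimate for $\FL$ in Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:subdiv} to $\gamma$, then to the resulting loops, and so on. After $k$ steps we have $(10^{-k}r)$--loops based in $B(x,2r)$. For large $k$ they satisfy \eqref{eq:tiny}. So \eqref{eq:dec} gives
$$\FL(\gamma)\le Nr\,(1+10^{-1}+10^{-2}+\cdots)+2\cdot10^{-k}r\le(2N+2)\,r.\qedhere$$
\end{proof}

\section{Almost Euclidean balls and generic loops}\label{sec:generic}

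The chart in Theorem~\ref{thm:known}(a) is not known to have a uniformly Lipschitz inverse. An averaging argument of Federer--Fleming type shows that this is not needed for filling loops. Bi-Lipschitz charts near regular points of limit spaces have recently been announced in \cite{OAI26}; we do not use them.

\begin{lem}\label{lem:euclid}
Suppose that $s\le\eps_0$ and $B(z,s)$ is $\eps_0$--Euclidean. Then every Lipschitz loop $\gamma$ in $B(z,s/100)$ bounds a Lipschitz disc in $B(z,s)$ of area at most $C(n)\,s\,\ell(\gamma)$.
\end{lem}

\begin{proof}
Rescale so that $s=4$, and let $u$ be the chart from Theorem~\ref{thm:known}(a). We have $|u|\ge1/8$ on $\partial B(z,1/2)$. So $u(B(z,1/2))$ contains the ball $B\subset\R^n$ of radius $1/8$ about the origin. The loop $c:=u\circ\gamma$ lies in $B$ and satisfies $|c'|\le2|\gamma'|$.

For $a\in B$, let $H_a$ be the image under $u^{-1}$ of the Euclidean cone over $c$ with vertex $a$. It is a Lipschitz disc with boundary $\gamma$. Let $w(\xi)$ be the product of the two largest singular values of $Du^{-1}(\xi)$. Then
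$$\Area(H_a)\le\int_{S^1}|c'(\varphi)|\int_0^1w\big(c(\varphi)+t(a-c(\varphi))\big)\,|a-c(\varphi)|\,dt\,d\varphi.$$
Fix $\varphi$ and put $p:=\gamma(\varphi)$. In polar coordinates about $u(p)$ one sees that the integral over $a\in B$ of the inner integral is at most
$$C(n)\int_Bw(\xi)\,|\xi-u(p)|^{1-n}\,d\xi.$$
Substitute $\xi=u(q)$. The product of $w(u(q))$ with the Jacobian of $u$ at $q$ is the product of the $n-2$ largest singular values of $Du(q)$, and so is at most $2^{n-2}$. The last expression is therefore at most
$$C(n)\int_{B(z,1)}d(p,q)^{-(n-1)(1+\frac1{2n})}\,dq.$$
Since $(n-1)(1+\frac1{2n})<n-\frac12$, Bishop's inequality bounds this by a constant depending only on $n$. So the average of $\Area(H_a)$ over $a\in B$ is at most $C(n)\ell(\gamma)$.
\end{proof}

We next move a loop away from the singular region. The generic segments are chosen in local covers, which keeps the homotopy class under control.

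\begin{lem}\label{lem:generic}
Let $m:=10^5$ and $\eps>0$. There is $\sigma=\sigma(n,v,\eps)\in(0,1)$ such that every $r$--loop $\gamma$ based at $x$, with $r\le1$, decomposes into $m$ $(10r/m)$--loops based on $\gamma$ and a loop $c$ with the following properties:
\begin{enumerate}
\item[(i)] $\ell(c)\le3r$, and $c$ is contained and contractible in $B(x,r)$;
\item[(ii)] $B(q,\sigma r)$ is $\eps$--Euclidean for every point $q$ on $c$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\rho:=r/m$. Write $\gamma=a_1\cdots a_m$, where $a_i$ runs from $x_i$ to $x_{i+1}$, has length at most $\rho$, and indices are taken modulo $m$. Choose points $z_i\in B(x_i,\rho)$ independently and uniformly at random. Almost surely there is a unique minimal geodesic $\beta_i$ from $x_i$ to $z_i$.

Fix $i$. In $M_{x_i,10\rho}$ lift the paths $\beta_i$ and $a_i\beta_{i+1}$, starting at $\tilde x_i$. Their endpoints are independent and uniformly distributed on sets $A,A'\subset B(\tilde x_i,2\rho)$ of volumes $\vol B(x_i,\rho)$ and $\vol B(x_{i+1},\rho)$. Join the two endpoints by a minimal geodesic, and let $c_i$ be its projection to $M$. Then $\ell(c_i)\le3\rho$. The loop $a_i\beta_{i+1}c_i^{-1}\beta_i^{-1}$ has length at most $6\rho$ and lifts to a closed loop, so it is a $10\rho$--loop. Thus $\gamma$ decomposes into these $m$ loops and $c:=c_1\cdots c_m$. Property (i) holds because $B(x_i,10\rho)\subset B(x,r)$.

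Let $s\le\rho$ and $\Sigma:=\Sigma(\eps,s)$. By Lemma~\ref{lem:count} and Theorem~\ref{thm:known}(b), the preimage of $\Sigma$ in $B(\tilde x_i,4\rho)$ has volume at most $C(s/\rho)^{3/2}\rho^n$, where $C=C(n,v,\eps)$. By \eqref{eq:segment}, the expected length of the part of $c_i$ in $\Sigma$ is at most $C\rho(s/\rho)^{3/2}$.

Suppose $c_i$ passes through a point $q$ for which $B(q,s)$ is not $\eps$--Euclidean. Then $B(q,s)\subset\Sigma$. So either $z_i\in\Sigma$, or $c_i$ has length at least $s$ in $\Sigma$. By Markov's inequality, the probability that this happens for some $i$ is at most
$$Cm\big((s/\rho)^{3/2}+(s/\rho)^{1/2}\big).$$
This is less than $1$ if $s=\sigma r$ and $\sigma$ is small in terms of $n,v,\eps$.
\end{proof}

\section{The area estimate}\label{sec:area}

Set $\Phi_y:=\theta_y\Theta_y$. Given $\delta\in(0,1)$, we say that $y$ is \emph{$\delta$--pinched at scale $r$} if
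$$100r\le\delta\qquad\text{and}\qquad\Phi_y(\delta r)\le(1+\delta)\,\Phi_y(100r).$$
Both $\theta_y$ and $\Theta_y$ are non-increasing, so each of them then varies by a factor of at most $1+\delta$ on $[\delta r,100r]$.

\begin{prop}\label{prop:cone}
There are $\delta,C_1>0$ with the following property. Let $\gamma$ be an $r$--loop based at $x$, and suppose that some $y\in B(x,2r)$ is $\delta$--pinched at scale $r$. Then there are finitely many $r_i$--loops $\gamma_i$ based in $B(x,2r)$ such that
$$\FA(\gamma)\le C_1r^2+\sum_i\FA(\gamma_i)\qquad\text{and}\qquad\sum_ir_i^2\le\frac{r^2}{100}.$$
\end{prop}

\begin{proof}
We first fix the constants. Let $\eps:=\eps_0/2$, let $\sigma$ be given by Lemma~\ref{lem:generic}, and put $\lambda_*:=10^{-3}$. Choose an integer $J$ and then $\tau>0$ with
$$J\ge\frac{2000}{\lambda_*\sigma},\qquad\tau\le\min\Big\{\frac{\eps\lambda_*\sigma}{6},\frac{\lambda_*}{4J}\Big\}.$$
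Let $\delta<\min\{3^{-n},\eps_0,1/20\}$ be so small that Theorem~\ref{thm:known}(c) holds with $\tau/50$ in place of $\tau$.

Apply Lemma~\ref{lem:generic} to $\gamma$, and put $s:=\sigma r$. The resulting loop $c$ is contained and contractible in $B(y,3r)$. We will shrink it towards $y$ through almost Euclidean balls.

By Theorem~\ref{thm:known}(c), there are a geodesic cone with vertex $o$ and a metric on $B(y,50r)\sqcup B(o,50r)$, extending the given ones, such that $d(y,o)<\tau r$ and each ball lies in the $\tau r$--neighborhood of the other. Both spaces are geodesic. Hence, if $q\in B(y,10r)$ and a point $\hat q$ of the cone satisfy $d(q,\hat q)<\tau r$, then
\begin{equation}\label{eq:balls}
d_{GH}\big(B(q,t),B(\hat q,t)\big)\le3\tau r\qquad\text{for all }t\le r.
\end{equation}

Divide $c$ into $J$ arcs of length at most $3r/J$, with endpoints $q_{j,0}$, $j\in\mathbb Z/J$. Choose $\hat q_j$ in the cone with $d(q_{j,0},\hat q_j)<\tau r$. Then $d(o,\hat q_j)\le4r$. Let $h_\lambda$ denote the dilation of the cone by the factor $\lambda$, and let $1=\lambda_0>\dots>\lambda_J=\lambda_*$ be equally spaced. For $1\le l\le J$ choose $q_{j,l}\in M$ within distance $\tau r$ of $h_{\lambda_l}(\hat q_j)$. All these points lie in $B(y,5r)$.

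The ball $B(q_{j,0},s)$ is $\eps$--Euclidean. Apply \eqref{eq:balls}, dilate, and apply \eqref{eq:balls} again. This shows that the distance from $B(q_{j,l},\lambda_ls)$ to the Euclidean ball of the same radius is at most
$$\lambda_l(\eps s+3\tau r)+3\tau r\le2\eps\lambda_ls.$$
So $B(q_{j,l},\lambda_ls)$ is $\eps_0$--Euclidean.

Join neighboring points of the grid $(q_{j,l})$ by minimal geodesics, except that for $l=0$ we keep the arcs of $c$. The edge from $q_{j,l}$ to $q_{j+1,l}$ has length at most
$$\lambda_l(3r/J+2\tau r)+2\tau r\le4\lambda_lr/J.$$
The edge from $q_{j,l}$ to $q_{j,l+1}$ has length at most $4r/J+2\tau r\le5r/J$. Each of the $J^2$ quadrilaterals of the grid thus has perimeter at most $20r/J\le\lambda_*s/100$. By Lemma~\ref{lem:euclid} it bounds a disc in $B(y,10r)$ of area at most $C(n)r^2$.

The innermost loop, given by $l=J$, has length at most $4\lambda_*r$, and $d(y,q_{0,J})\le5\lambda_*r$. Conjugating it by a minimal geodesic from $y$ gives a loop $c'$ at $y$ with
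$$\ell(c')\le14\lambda_*r\le r/40\qquad\text{and}\qquad\FA(c)\le C(n)J^2r^2+\FA(c').$$
The loop $c'$ is contractible in $B(y,10r)$, since $c$ and all the quadrilaterals are. Moreover $\Theta_y(r/20)\le(1+\delta)\Theta_y(10r)$. By Lemma~\ref{lem:stable}, $c'$ is an $(r/20)$--loop.

Let the $\gamma_i$ be $c'$ and the $m$ small loops from Lemma~\ref{lem:generic}. Then
$$\sum_ir_i^2=\frac{r^2}{400}+\frac{100\,r^2}{m}\le\frac{r^2}{100}.\qedhere$$
\end{proof}

From now on $\delta$ is the constant of Proposition~\ref{prop:cone}.

\begin{lem}\label{lem:scales}
There is $N_1$ with the following property. If $y\in M$ and $R\ge t_1>t_2>\cdots$ satisfy $t_{j+1}\le t_j/10$, then $y$ fails to be $\delta$--pinched at no more than $N_1$ of the scales $t_j$.
\end{lem}

\begin{proof}
At most $1+\log_{10}(100R/\delta)$ of the scales satisfy $100t_j>\delta$. For the others, the intervals $[\delta t_j,100t_j]$ lie in $(0,1]$, and every point lies in at most $1+\log_{10}(100/\delta)$ of them. If $y$ is not pinched at such a scale $t_j$, then $\log\Phi_y$ drops by more than $\log(1+\delta)$ across the corresponding interval. By \eqref{eq:ratio}, the total drop of the monotone function $\log\Phi_y$ on $(0,1]$ is at most $2\log(V(1)/v)$.
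\end{proof}

\begin{proof}[Proof of the estimate for $\FA$ in Theorem~\ref{thm:main}]
We construct a rooted tree. Each node $\nu$ carries a scale $r_\nu$ and an $r_\nu$--loop $\gamma_\nu$ with base point $x_\nu$, and the root carries $r$ and $\gamma$. Call $\nu$ \emph{good} if some point of $B(x_\nu,2r_\nu)$ is $\delta$--pinched at scale $r_\nu$, and \emph{bad} otherwise. The children of a good node are given by Proposition~\ref{prop:cone}, and those of a bad node by Proposition~\ref{prop:subdiv}. In both cases every child has scale at most $r_\nu/10$ and base point in $B(x_\nu,2r_\nu)$.

We claim that every node $\mu$ has at most $N_1$ bad ancestors. If $\nu$ is a bad ancestor then its children are based in $B(x_\nu,r_\nu)$, and so
$$d(x_\nu,x_\mu)\le r_\nu+2r_\nu(10^{-1}+10^{-2}+\cdots)<2r_\nu.$$
Hence $x_\mu$ is not pinched at scale $r_\nu$. The claim follows from Lemma~\ref{lem:scales}.

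Give the edge from a node $\nu$ to its child $\nu'$ the weight $100\,r_{\nu'}^2/r_\nu^2$ if $\nu$ is good, and $1/N$ if $\nu$ is bad. The weights of the edges leaving a node sum to at most $1$. Let $\pi_\mu$ be the product of the weights along the path from the root to $\mu$. Then the sum of the $\pi_\mu$ over the nodes of depth $k$ is at most $1$. By the claim, such a node satisfies $r_\mu^2\le N^{N_1}100^{-k}\pi_\mu r^2$. Therefore
$$S_k:=\sum_{\mu\text{ of depth }k}r_\mu^2\le N^{N_1}100^{-k}r^2.$$

All base points lie in the ball of radius $3r$ about the base point of $\gamma$. So for large $k$ the loops of depth $k$ satisfy \eqref{eq:tiny}. By \eqref{eq:dec} and Proposition~\ref{prop:cone},
$$\FA(\gamma)\le C_1(S_0+\dots+S_{k-1})+S_k\le2(C_1+1)N^{N_1}r^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Bishop--Gromov, $M$ satisfies \eqref{eq:hyp} with a volume bound depending only on $n,v,D$. For (i), cut $\gamma$ into at most $\ell(\gamma)+1$ arcs of length at most $1$, and join their endpoints to the base point by minimal geodesics. This decomposes $\gamma$ into at most $\ell(\gamma)+1$ loops, each of which is a $(2D+1)$--loop. Now apply Theorem~\ref{thm:main}.

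For (ii), Zhu \cite{Zhu93} proved that there are $\Lambda\ge1$ and $l_0>0$, depending only on $v,D$, such that $B(x,t)$ is contractible in $B(x,\Lambda t)$ for $t\le l_0$. So a non-constant loop with $\ell(\gamma)\le l_0$ is a $\Lambda\ell(\gamma)$--loop, and Theorem~\ref{thm:main} applies. By \cite{LWY20}, a local quadratic isoperimetric inequality with uniform constants passes from proper length spaces to their ultralimits, with Sobolev fillings. After decreasing $l_0$, this gives the last statement.
\end{proof}

\section{Closed geodesics and minimal spheres}\label{sec:appl}

Let $M\in\cM(n,v,D)$ be simply connected, and let $k$ be the least integer with $\pi_k(M)\ne0$. Then $2\le k\le n$. Let $P$ be the unit sphere in $\R^k$. The next proposition is a version of the shortening argument of Gromov \cite{Gro78} and Nabutovsky--Rotman \cite{NR13}. We include a proof.

\begin{prop}\label{prop:family}
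There is a smooth family of closed curves $\gamma_t\colon S^1\to M$, $t\in P$, of lengths at most $L=L(n,v,D)$, which is not homotopic to a family of constant curves.
\end{prop}

\begin{proof}
Fix $p\in M$. There is $S=S(n,v,D)$ such that any two paths $\alpha,\beta$ of length at most $D+1$ from $p$ to a common endpoint are homotopic, with fixed endpoints, through paths of length at most $S$. Indeed, deform $\alpha$ to $\alpha\beta^{-1}\beta$ and apply Theorem~\ref{thm:main} to the $(2D+2)$--loop $\alpha\beta^{-1}$.

Take a Lipschitz family of loops $\gamma_t\colon[0,1]\to M$ at $p$ which represents a non-zero element of $\pi_{k-1}(\Omega_pM)=\pi_k(M)$. After a reparametrization independent of $t$, the interval $[0,1]$ is divided into subintervals on which, alternately, all $\gamma_t$ have length at most $1$ and all $\gamma_t$ are constant. Choose $\eta>0$ such that all $\gamma_t$ have length at most $1$ on every interval of length $\eta$.

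For fixed $t_0$ there is a continuous family of paths from $p$ to $\gamma_{t_0}(a)$, $a\in[0,1]$, of lengths at most $S$. On a subinterval of the first kind, use a minimal geodesic followed by the arc traversed so far. On a subinterval of the second kind, deform this path to a minimal geodesic. Appending short geodesics gives such a family for all $t$ near $t_0$. We thus find a finite open cover $(U_i)$ of $P$ of multiplicity at most $k$, and paths $\sigma_i(t,a)$ from $p$ to $\gamma_t(a)$ of length at most $S+1$, which depend continuously on $(t,a)\in U_i\times[0,1]$.

For $t\in U_i$ and $a\le b$ define a deformation $\Psi_i(t,a,b,\lambda)$, $\lambda\in[0,1]$, of the path $\gamma_t|_{[a,b]}$ with fixed endpoints. For $\lambda\le\frac12$, grow the backtrack $\sigma_i(t,a)^{-1}\sigma_i(t,a)$ at its initial point. For $\lambda\ge\frac12$, use the paths
$$\sigma_i(t,a)^{-1}\,\sigma_i(t,c)\,\gamma_t|_{[c,b]},$$
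with $c$ moving from $a$ to $b$. The lengths are at most $2S+2+\ell(\gamma_t|_{[a,b]})$, and at most $2S+2$ when $\lambda=1$.

Let $(\phi_i)$ be a partition of unity subordinate to $(U_i)$. Set $a_i:=\phi_1+\dots+\phi_i$ and $\lambda_i:=\min\{1,\phi_i/\eta\}$. For $\mu\in[0,1]$ and every $i$ with $\phi_i(t)>0$, replace the restriction of $\gamma_t$ to $[a_{i-1}(t),a_i(t)]$ by $\Psi_i(t,a_{i-1}(t),a_i(t),\mu\lambda_i(t))$. This is a continuous homotopy of the family, because the $i$th piece shrinks uniformly to a point as $\phi_i(t)\to0$. For $\mu=1$ each loop consists of at most $k$ pieces of length at most $2S+3$. Passing to broken geodesics and mollifying, we obtain a smooth family of closed curves of lengths at most $n(2S+3)+1$.

Suppose this family were homotopic to a family of constant curves. Evaluation at the base point shows that the latter family is null-homotopic. So our class would vanish in $\pi_{k-1}$ of the free loop space. But $\pi_{k-1}(\Omega_pM)$ injects into this group, since the evaluation fibration has a section.
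\end{proof}

Embed $M$ isometrically in a Euclidean space. Let $\cW$ denote the space of maps from $S^2$, or from the closed unit disc, to $M$ which lie in $W^{1,q}$ for all $q<\infty$. We give it the topology induced by these norms, in which area is continuous. For a smooth closed curve $\gamma$, let $\cD(\gamma)\subset\cW$ be the set of discs with boundary values $\gamma$. The following lemma is contained in the method of Sacks--Uhlenbeck \cite{SU81}; compare also \cite{CM08}.

\begin{lem}\label{lem:SU}
Suppose $M$ contains no minimal two-sphere of area at most $B$. Then every continuous family of spheres $f_b\in\cW$ of area less than $B$, over a compact parameter space, can be deformed in $\cW$ to a family of constant maps through spheres of area less than $B$.
\end{lem}

\begin{proof}
After mollifying and projecting to $M$, we may assume that the family is continuous in $C^\infty$. Let $g$ be the metric of $M$ and $g_0$ the round metric. For small $\eta>0$ the metrics $g_b:=f_b^*g+\eta g_0$ have area less than $B$. The normalized conformal diffeomorphisms from $(S^2,g_0)$ to $(S^2,(1-\lambda)g_0+\lambda g_b)$ depend continuously on $(b,\lambda)$ in $C^\infty$, see \cite{ES70}. Precomposing with them preserves areas and deforms the family to one with $\frac12\int|df_b|^2<B$. For $\alpha>1$ close to $1$ we then have $E_\alpha(f_b)<B$ for all $b$, where
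$$E_\alpha(f):=\frac12\int_{S^2}\big((1+|df|^2)^\alpha-1\big)\ge\Area(f).$$

By \cite[Sections 2--4]{SU81}, $E_\alpha$ satisfies the Palais--Smale condition on $W^{1,2\alpha}(S^2,M)$. Moreover, a sequence of non-constant critical points with $E_\alpha\le B$ and $\alpha\to1$ produces, as a limit or as a bubble, a minimal two-sphere of area at most $B$. So for $\alpha$ close to $1$ the functional $E_\alpha$ has no critical value in $(0,B]$. The family can therefore be deformed within $\{E_\alpha<B\}$ into an arbitrarily low sublevel set.

Maps in such a set have small oscillation, since $2\alpha>2$. Interpolating linearly to their mean values and projecting to $M$ contracts them through maps of small area. A final mollification makes the whole deformation continuous in $\cW$ and preserves the strict area bound.
\end{proof}

\begin{lem}\label{lem:discs}
Let $\gamma$ be a smooth closed curve with $\FA(\gamma)<A$. Suppose $M$ contains no minimal two-sphere of area at most $B+A$. Then every continuous family $w_b\in\cD(\gamma)$ of discs of area less than $B$, over a compact parameter space, can be deformed in $\cD(\gamma)$ to a family independent of $b$ through discs of area less than $B+2A$.
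\end{lem}

\begin{proof}
Choose a smooth disc $u_0\in\cD(\gamma)$ of area less than $A$, and let $\gamma^\lambda$ be the closed curve $e^{i\varphi}\mapsto u_0(\lambda e^{i\varphi})$. The circles of radii $\frac14,\frac12,\frac34$ cut the unit disc into a disc $D_1$ and annuli $D_2,D_3,D_4$.

For $\rho\in[0,1]$ define $w_b^\rho$ as follows. On $D_1$ it is a rescaled copy of $w_b$. Moving outwards, it runs through the curves $\gamma^\lambda$, where $\lambda$ decreases linearly from $1$ to $\rho$ on $D_2$, equals $\rho$ on $D_3$, and increases linearly from $\rho$ to $1$ on $D_4$. These discs have area less than $B+2A$. Letting $D_1$ grow to the whole disc deforms $w_b^1$ to $w_b$ without changing the area. So it suffices to contract the family $w_b^0$.

Let $\psi\colon D_1\cup D_2\to S^2$ be the rotationally symmetric map which takes the circle of radius $\lambda$ to the parallel at distance $2\pi\lambda$ from the north pole. On $D_1\cup D_2$ we have $w_b^0=f_b\circ\psi$, where $f_b\in\cW$ is the sphere obtained by gluing $w_b$ and $u_0$. It has area less than $B+A$. Precomposition with $\psi$ preserves area. It is also continuous in $\cW$, because $\psi$ is Lipschitz and the Jacobian of $\psi^{-1}$ lies in $L^{3/2}$.

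Lemma~\ref{lem:SU} gives a deformation $f_{b,\mu}$, $\mu\in[0,1]$, of $f_b$ to constant maps. Deform $w_b^0$ by using $f_{b,\mu}\circ\psi$ on $D_1\cup D_2$ and leaving it unchanged on $D_4$. On $D_3$ use the radial map which follows the track of the south pole from time $\mu$ back to time $0$. Here the track is replaced by a broken geodesic with a fixed large number of breaks. Radial maps have zero area, so all areas stay below $B+2A$. For $\mu=1$ the map is radial on $D_1\cup D_2\cup D_3$. Retracting it along its own path to the constant $u_0(0)$ gives a disc which does not depend on $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:appl}]
We start with (i). If $\pi_1(M)\ne0$ then there is a non-contractible loop of length at most $2D$, and a shortest curve in its free homotopy class is a closed geodesic. If $M$ is simply connected, Birkhoff's min-max argument applied to the family of Proposition~\ref{prop:family} yields a non-constant closed geodesic of length at most $L$.

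We turn to (ii). Only finitely many groups occur as fundamental groups in $\cM(n,v,D)$, by \cite{And90}. So if $\pi_1(M)$ is finite, its order is bounded in terms of $n,v,D$. The universal cover has diameter at most $2D|\pi_1(M)|$, and minimal spheres in it project to minimal spheres of the same area. We may thus assume that $M$ is simply connected.

Let $(\gamma_t)_{t\in P}$ be the family of Proposition~\ref{prop:family}. By Corollary~\ref{cor:main} there is $A=A(n,v,D)$ with $\FA(\gamma_t)<A$ for all $t$. Put $B_j:=A+j(2A+1)$, and suppose that $M$ contains no minimal two-sphere of area at most $B_n$. We will find a continuous family of discs $u_t\in\cD(\gamma_t)$, $t\in P$. It deforms $(\gamma_t)$ to a family of constant curves, which is a contradiction.

For nearby $t,t'\in P$ define $T_{t,t'}\colon\cD(\gamma_t)\to\cD(\gamma_{t'})$ as follows. Rescale a given disc to radius $1-|t-t'|$, and interpolate between $\gamma_t$ and $\gamma_{t'}$ by short geodesics on the remaining annulus. The derivatives on this annulus are uniformly bounded. So $T_{t,t'}u$ is jointly continuous in $(t,t',u)$, and $T_{t,t}$ is the identity. Triangulate $P$ so finely that $T_{t,t'}$ is defined and increases area by at most $\frac12$ whenever $t$ and $t'$ lie in a common simplex.

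We construct $u_t$ over the $j$--skeleton, with areas less than $B_j$, by induction on $j$. For $j=0$ choose any smooth fillings of area less than $A$. Let $\Delta$ be a $j$--simplex with $j\ge1$. View it as a cone over $\partial\Delta$ with vertex $t_0$ and coordinates $(b,\mu)\in\partial\Delta\times[0,1]$, where $\mu=0$ on $\partial\Delta$.

For $\mu\le\frac12$ let $\kappa(b,\mu)$ move in $\Delta$ from $b$ to $t_0$ along the cone line, and set $w_{b,\mu}:=T_{b,\kappa(b,\mu)}u_b$. For $\mu\ge\frac12$ set $\kappa(b,\mu):=t_0$, and let $w_{b,\mu}$ be the contraction of the family $w_{b,1/2}\in\cD(\gamma_{t_0})$ given by Lemma~\ref{lem:discs}. Then $\kappa$ and $w$ are continuous on $\Delta$, and $w_t\in\cD(\gamma_{\kappa(t)})$ has area less than $B_{j-1}+\frac12+2A$. The discs $u_t:=T_{\kappa(t),t}w_t$ agree with the given ones over $\partial\Delta$ and have area less than $B_j$. This completes the induction, and proves (ii) with $C=B_n$.
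\end{proof}

We close with two examples concerning the hypotheses of Theorem~\ref{thm:main}.

\begin{example}\label{ex:EH}
The Eguchi--Hanson space admits a free isometric involution. The quotient is complete and Ricci-flat, has Euclidean volume growth, and has fundamental group $\mathbb Z/2$; compare \cite{And90}. All its rescalings satisfy \eqref{eq:hyp} with the same $v$, and they contain arbitrarily short non-contractible loops. So a bound on the length alone does not suffice in Theorem~\ref{thm:main}.
\end{example}

\begin{example}\label{ex:collapse}
Let $T^2$ act on the product of two unit three-spheres by the Hopf actions. Let $M_j$ be the quotient by a circle subgroup, chosen so that the circle bundle $M_j\to S^2\times S^2$ has Euler class $(2j+1,2)$. The manifolds $M_j$ are simply connected and have non-negative sectional curvature. Their diameters and fiber lengths are bounded independently of $j$, so the fibers are $r$--loops for a fixed $r$.

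A disc bounding a fiber projects to a sphere in $S^2\times S^2$ whose class $(a,b)$ satisfies $(2j+1)a+2b=\pm1$. Then $a$ is odd, so $|b|\ge j$. The projection to the second factor is $1$--Lipschitz and this factor has area $\pi$. Hence the disc has area at least $\pi j$, and the area estimate fails without a lower volume bound.
\end{example}

\begin{thebibliography}{99}

\bibitem{And90} M.~T. Anderson. Short geodesics and gravitational instantons. \emph{J. Differential Geom.}, 31:265--275, 1990.

\bibitem{CC96} J.~Cheeger and T.~H. Colding. Lower bounds on Ricci curvature and the almost rigidity of warped products. \emph{Ann. of Math.}, 144:189--237, 1996.

\bibitem{CC97} J.~Cheeger and T.~H. Colding. On the structure of spaces with Ricci curvature bounded below. I. \emph{J. Differential Geom.}, 46:406--480, 1997.

\bibitem{CJN21} J.~Cheeger, W.~Jiang, and A.~Naber. Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below. \emph{Ann. of Math.}, 193:407--538, 2021.

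\bibitem{CN13} J.~Cheeger and A.~Naber. Lower bounds on Ricci curvature and quantitative behavior of singular sets. \emph{Invent. Math.}, 191:321--339, 2013.

\bibitem{CN15} J.~Cheeger and A.~Naber. Regularity of Einstein manifolds and the codimension 4 conjecture. \emph{Ann. of Math.}, 182:1093--1165, 2015.

\bibitem{Col97} T.~H. Colding. Ricci curvature and volume convergence. \emph{Ann. of Math.}, 145:477--501, 1997.

\bibitem{CM08} T.~H. Colding and W.~P. Minicozzi II. Width and finite extinction time of Ricci flow. \emph{Geom. Topol.}, 12:2537--2586, 2008.

\bibitem{ES70} C.~J. Earle and A.~Schatz. Teichm\"uller theory for surfaces with boundary. \emph{J. Differential Geom.}, 4:169--185, 1970.

\bibitem{GL17} P.~Glynn-Adey and Y.~Liokumovich. Width, Ricci curvature, and minimal hypersurfaces. \emph{J. Differential Geom.}, 105:33--54, 2017.

\bibitem{Gro78} M.~Gromov. Homotopical effects of dilatation. \emph{J. Differential Geom.}, 13:303--310, 1978.

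\bibitem{Gro83} M.~Gromov. Filling Riemannian manifolds. \emph{J. Differential Geom.}, 18:1--147, 1983.

\bibitem{GP88} K.~Grove and P.~Petersen. Bounding homotopy types by geometry. \emph{Ann. of Math.}, 128:195--206, 1988.

\bibitem{HKRX20} H.~Huang, L.~Kong, X.~Rong, and S.~Xu. Collapsed manifolds with Ricci bounded covering geometry. \emph{Trans. Amer. Math. Soc.}, 373, 2020.

\bibitem{LW17} A.~Lytchak and S.~Wenger. Area minimizing discs in metric spaces. \emph{Arch. Ration. Mech. Anal.}, 223:1123--1182, 2017.

\bibitem{LWY20} A.~Lytchak, S.~Wenger, and R.~Young. Dehn functions and H\"older extensions in asymptotic cones. \emph{J. Reine Angew. Math.}, 763:79--109, 2020.

\bibitem{NR03} A.~Nabutovsky and R.~Rotman. Upper bounds on the length of a shortest closed geodesic and quantitative Hurewicz theorem. \emph{J. Eur. Math. Soc.}, 5:203--244, 2003.

\bibitem{NR06} A.~Nabutovsky and R.~Rotman. Curvature-free upper bounds for the smallest area of a minimal surface. \emph{Geom. Funct. Anal.}, 16:453--475, 2006.

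\bibitem{NR13} A.~Nabutovsky and R.~Rotman. Length of geodesics and quantitative Morse theory on loop spaces. \emph{Geom. Funct. Anal.}, 23:367--414, 2013.

\bibitem{OAI26} OpenAI. Bi-Lipschitz coordinates at regular points of noncollapsed RCD spaces. Preprint, github.com/openai/math, 2026.

\bibitem{PW22} J.~Pan and G.~Wei. Semi-local simple connectedness of non-collapsing Ricci limit spaces. \emph{J. Eur. Math. Soc.}, 24, 2022.

\bibitem{Pap96} P.~Papasoglu. On the asymptotic cone of groups satisfying a quadratic isoperimetric inequality. \emph{J. Differential Geom.}, 44:789--806, 1996.

\bibitem{Per97} G.~Perelman. Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers. In \emph{Comparison geometry}, MSRI Publ. 30, pages 157--163. Cambridge Univ. Press, 1997.

\bibitem{Ril03} T.~R. Riley. Higher connectedness of asymptotic cones. \emph{Topology}, 42:1289--1352, 2003.

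\bibitem{Rot24} R.~Rotman. Positive Ricci curvature and the length of a shortest periodic geodesic. \emph{J. Geom. Anal.}, 34, 2024.

\bibitem{SU81} J.~Sacks and K.~Uhlenbeck. The existence of minimal immersions of 2-spheres. \emph{Ann. of Math.}, 113:1--24, 1981.

\bibitem{SW22} E.~Soultanis and S.~Wenger. Area minimizing surfaces in homotopy classes in metric spaces. \emph{Trans. Amer. Math. Soc.}, 375, 2022.

\bibitem{Whi88} B.~White. Homotopy classes in Sobolev spaces and the existence of energy minimizing maps. \emph{Acta Math.}, 160:1--17, 1988.

\bibitem{WZ20} N.~Wu and Z.~Zhu. An upper bound for the smallest area of a minimal surface in manifolds of dimension four. \emph{J. Geom. Anal.}, 30, 2020.

\bibitem{WZ22} N.~Wu and Z.~Zhu. Length of a shortest closed geodesic in manifolds of dimension four. \emph{J. Differential Geom.}, 122, 2022.

\bibitem{Zhu93} S.-H. Zhu. A finiteness theorem for Ricci curvature in dimension three. \emph{J. Differential Geom.}, 37:711--727, 1993.

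\end{thebibliography}
\end{document}
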